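\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\overline{\sigma}}

\title{Wilf's conjecture holds with finitely many exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Wilf's conjectural inequality $c\le en$ between the conductor of a numerical semigroup, its embedding dimension and the number of its elements below the conductor. We prove that at most finitely many numerical semigroups violate it. The proof is based on averaging over the Ap\'ery set, viewed as a staircase in a lattice, and on an entropy estimate for sums of generators.
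\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a numerical semigroup, that is, a submonoid of $\mathbb Z_{\ge0}$ with finite complement.

\begin{definition}
The \emph{multiplicity} $m$ of $S$ is its smallest positive element, and the \emph{embedding dimension} $e$ is the number of its minimal generators. The \emph{conductor} $c$ is the smallest integer such that $c+\mathbb Z_{\ge0}\subset S$. We put $n=|S\cap[0,c)|$.
\end{definition}

For $e=2$ the classical formula of Sylvester gives $c=2n$. In 1978 H. Wilf asked whether the following holds in general.

\begin{conjecture}[\cite{wilf}]\label{conj}
Every numerical semigroup satisfies $c\le en$.
\end{conjecture}

The conjecture was proved for $e\le3$ by R. Fr\"oberg, C. Gottlieb and R. H\"aggkvist (\cite{FGH}), for $2e\ge m$ by A. Sammartano (\cite{sam}), and for $c\le3m$ and for $3e\ge m$ by S. Eliahou (\cite{E1}, \cite{E2}). A. Moscariello and A. Sammartano (\cite{MS}) proved it for each fixed value of $\lceil m/e\rceil$ when $m$ is large and has no small prime factors. It has also been checked by computer for small multiplicity (\cite{BGOW}) and for semigroups with at most $100$ gaps (\cite{DEF}). See \cite{del} for a survey.

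The earlier result closest to ours is due to A. Zhai.

\begin{theorem}[\cite{zhai}]
Fix $e$ and $\eps>0$. Then all but finitely many numerical semigroups of embedding dimension $e$ satisfy $n/c>1/e-\eps$.
\end{theorem}

We remove both the error term and the restriction on $e$.

\begin{theorem}\label{main}
All but finitely many numerical semigroups satisfy $c\le en$.
\end{theorem}

\begin{corollary}
There is an absolute constant $c_0$ such that Conjecture \ref{conj} holds whenever one of the numbers $c,m,e$ exceeds $c_0$.
\end{corollary}

The proof uses compactness and does not give a value of $c_0$. Thus we do not exclude a finite set of counterexamples.

We represent the Ap\'ery set of $S$ by a staircase in $\mathbb Z_{\ge0}^{e-1}$ and average over its coordinate lines. This idea is taken from \cite{zhai}. It attaches to each generator a nonnegative number, which we call the \emph{defect}. We apply the averaging to test functions that depend on the whole factorization of an element, in the spirit of Stein's method.

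Suppose that there is an infinite sequence of counterexamples. In Section \ref{sec:d} we show that $e\to\infty$. In Section \ref{sec:defect} we prove that the average defect is small. For bounded $c/m$ this uses the entropy form of Pl\"unnecke's inequality, due to V. Kaimanovich and A. Vershik (\cite{KV}, see also \cite{tao}). In Section \ref{sec:small} we deduce that almost all generators lie in an interval of length $o(m)$. In Section \ref{sec:end} we compare these generators with each other and reach a contradiction. Of the known cases of Conjecture \ref{conj} we use only $e\le2$ and $2e\ge m$.

\section{The staircase of a semigroup}

\subsection{The Ap\'ery set}

Let $m<g_1<\dots<g_d$ be the minimal generators of $S$, where $d=e-1\ge1$. Put
$$a_k=g_k/m>1,\qquad q=c/m\ge1,\qquad \nu=n/m.$$
We call $x,y\in\mathbb Z^d$ \emph{congruent} if $\sum x_kg_k\equiv\sum y_kg_k\pmod m$. The standard basis vectors are denoted by $\ee_k$.

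\begin{definition}
In each residue class modulo $m$ take the smallest element of $S$, and write it as $\sum x_kg_k$ with $x\in\mathbb Z_{\ge0}^d$ lexicographically minimal. The set $D$ of these $m$ vectors is the \emph{staircase} of $S$.
\end{definition}

The staircase contains all $\ee_k$ and exactly one vector from each congruence class. If $x\in D$ and $0\le y\le x$ coordinatewise, then $y\in D$. Since $\sum x_kg_k\le c+m-1$ on $D$, the function
$$t(x)=q+1-\frac1m-\sum_ka_kx_k$$
is nonnegative on $D$. In particular, $\sum a_kx_k\le2q$.

We write $\PP$ and $\E$ for the uniform probability and the average over $D$, and $\E[f;A]$ for $\E[f\one_A]$. Let $\delta$ be the fractional part of $t$. It takes each of the values $0,\frac1m,\dots,\frac{m-1}m$ once. Therefore
$$\iota:=\E\delta=\frac{m-1}{2m},\qquad \PP(\delta\in J)=|J|+O(1/m)$$
for every arc $J\subset\mathbb R/\mathbb Z$. The residue class of $x$ contains $\fl{t(x)}$ elements of $S\cap[0,c)$, so $\nu=\E\fl t$. Finally, put
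$$\omega_k=\fl{\delta+a_k},\qquad \gamma_k=\omega_k/a_k,\qquad \pi=\PP(t\ge1).$$
Then $\E\gamma_k=1$, $\ \frac12\le\gamma_k\le2$ and $|\gamma_k-1|\le1/a_k$.

\begin{example}
Let $S$ be generated by $5,7,8$. Then $c=12$ and $D=\{0,\ee_1,\ee_2,2\ee_1,2\ee_2\}$. The values of $t$ are $\frac{16}5,\frac95,\frac85,\frac25,0$, and their integer parts add up to $n=5$.
\end{example}

\subsection{Defects}

\begin{definition}
For $x\in D$ let $x^{(k)}$ be the last point of $D$ on the ray $x+\mathbb Z_{\ge0}\ee_k$. The \emph{defect} of $g_k$ is $\sigma_k=\E\fl{t(x^{(k)})}$. We put $\bs=\frac1d\sum\sigma_k$ and $z_k=a_k\E x_k-\nu$.
\end{definition}

\begin{lemma}
For every function $G$ on $D$ one has
\begin{equation}\label{line}
\E G(x^{(k)})=\E G(x)-\E\big[x_k\big(G(x-\ee_k)-G(x)\big)\big].
\end{equation}
\end{lemma}

\begin{proof}
On a line parallel to $\ee_k$ with $l$ points in $D$, the sum of $(x_k+1)G(x)-x_kG(x-\ee_k)$ telescopes to $lG(x^{(k)})$.
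\end{proof}

Taking $G=\fl t$, $G=t$ and $G=\one_{t\ge1}$, we get
\begin{gather}
\nu=\E[x_k\omega_k]+\sigma_k,\qquad\text{hence}\quad a_k\E x_k\le2\nu,\quad\sigma_k\le\nu,\label{nu}\\
z_k+\sigma_k=\E[x_k(a_k-\omega_k)]=\E[\delta(x)-\delta(x^{(k)})]\le\min(\E x_k,\pi),\label{z}\\
\pi\le\E x_k+\sigma_k.\label{pi}
\end{gather}
In \eqref{z} we used that $x^{(k)}=x$ when $t(x)<1$.

\begin{lemma}\label{counter}
Suppose that $en<c$. Then $d\nu<q\le3d\nu$, and
\begin{equation}\label{sum}
\sum_k\sigma_k<\sum_k(z_k+\sigma_k),\qquad\text{in particular}\quad\bs<1.
\end{equation}
If $\psi$ is a convex combination of the functions $\gamma_l$ and $T_k=\E[a_kx_k\psi]-\nu$, then
\begin{equation}\label{T}
\sum_kT_k>\frac\iota2-\nu(\max\psi-1).
\end{equation}
\end{lemma}

\begin{proof}
The assumption says that $(d+1)\nu<q$. We have $\sum a_kx_k=q+(1-\frac1m-\delta)-\fl t$. Averaging gives $\sum a_k\E x_k=q+\iota-\nu$. Hence $\sum z_k>0$, and $q\le(2d+1)\nu$ by \eqref{nu}. To get \eqref{T}, multiply by $\psi$ before averaging and use $\E\psi=1$, $\psi\ge\frac12$.
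\end{proof}

\subsection{Conventions}

From now on we assume that Theorem \ref{main} is false, and fix an infinite sequence of distinct semigroups with $en<c$. We pass to subsequences freely. The symbols $o,O,\lesssim,\asymp$ refer to this sequence. The estimates may depend on parameters fixed earlier, and they are uniform in $k$. ``Almost all $k$'' means all but $o(d)$ indices, and ``almost all $x$'' means all but $o(m)$ points of $D$.

\section{Bounded embedding dimension}\label{sec:d}

\begin{theorem}
One has $d\to\infty$.
\end{theorem}

\begin{proof}
Otherwise we may assume that $d\ge2$ is constant. If $q$ were bounded, so would be $m=|D|$ and $c$. So we may assume that $q\to\infty$ and $a_k/q\to\alpha_k\in[0,1]$.

Fix a small $\eps>0$. Call $y\in D$ \emph{bad} if $t(y^{(k)})\ge\eps q$ for some $k$. Since $\sigma_k<d$, there are $O(m/q)$ bad points. Let $D_0=\{x\in D:\sum a_kx_k\le2\eps q\}$. Dividing coordinates by $\lceil1/\eps\rceil$ and rounding down maps $D$ into $D_0$, so $|D_0|\gtrsim m$.

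We claim that $D$ contains every $v\in\mathbb Z_{\ge0}^d$ with $\sum a_kv_k\le(1-3\eps)q$. Indeed, if $x\in D_0$ and $x+v\notin D$, then one of the points $x+\sum_{i<k}v_i\ee_i$ belongs to $D$ and is bad. This happens for only $O(m/q)$ points $x$. So $x+v\in D$ for some $x$, and $v\in D$. We consider three cases.

(1) Let $\alpha_i=0<\alpha_k$ for some $i,k$, and take $\eps<\alpha_k/10$. On each line parallel to $\ee_i$ that meets $D_0$, the claim shows that a proportion $\gtrsim1$ of the points of $D$ satisfy $\alpha_kq/3<t<2\alpha_kq/3$. These points have $x^{(k)}=x$, so there are $\gtrsim m$ bad points. This is a contradiction.

(2) Let all $\alpha_k$ vanish. We use Minkowski's difference set argument. Consider the integer vectors whose positive and negative parts both satisfy $\sum a_kv_k\le(1-3\eps)q/2$. They are pairwise incongruent: if $u-v$ is congruent to $u'-v'$, then $u+v'$ and $u'+v$ are congruent points of $D$, and so they coincide. With $V=q^d/(d!\prod a_k)$, their number is
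$$(1+o(1))\binom{2d}d\Big(\frac{1-3\eps}2\Big)^dV.$$
But $m\le(1+o(1))V$ and $\binom{2d}d>2^d$. For small $\eps$ this is a contradiction.

(3) Let all $\alpha_k$ be positive. We may assume that $D$ is constant. Then $t(x^{(k)})$ is bounded, so $\sum_i\alpha_ix^{(k)}_i=1$ for all $x\in D$ and all $k$. Taking $x=0$ and $x=\ee_i$, we see that all ratios $\alpha_i/\alpha_k$ are integers. Hence all $\alpha_k$ equal $1/r$ for an integer $r$, and $D=\{v\ge0:\sum v_k\le r\}$.

If $r=1$ then $e=m$, and the conjecture holds. If $r\ge2$, consider the vectors $u\ge0$ with $\sum u_i\le r-1$, together with the vectors $u-\ee_k$ for such $u$ with $u_k=0$. As in (2), they are pairwise incongruent. Their number is
$$\binom{r+d-1}d+d\binom{r+d-2}{d-1}>\binom{r+d}d=m,$$
which is again a contradiction.
\end{proof}

\section{The average defect}\label{sec:defect}

In this section we prove the following statement.

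\begin{theorem}\label{defect}
One has $\bs=o(\nu)$.
\end{theorem}

\subsection{The case of bounded $q$}

Let $H$ denote Shannon entropy. The inequality of Kaimanovich and Vershik (\cite{KV}, \cite{tao}) states that
$$H(Y+W+W')-H(Y+W)\le H(Y+W')-H(Y)$$
for independent integer random variables with finitely many values. We identify a vector with coordinates $0$ and $1$ with a set of generators.

\begin{lemma}\label{bounded}
Suppose that $q\to q_\infty<\infty$. Along a subsequence, almost all $x\in D$ are sets of the same size $r$, and $\bs=o(\nu)$.
\end{lemma}

\begin{proof}
We have $\pi\le\nu<q/d\to0$. If $x_k\ge2$, then $y=x-\ee_k$ has $t(y)\ge1$ and $y_k\ge1$. So there are at most $2q\pi m$ such points $x$. Thus almost all $x$ are sets of bounded size with $t(x)<1$. List the numbers $a_k$, $k\in x$, in increasing order, and assume that the distribution of this list converges.

Let $\alpha=(\alpha_1,\dots,\alpha_r)$ lie in the support of the limit. For fixed $\eps>0$ let $\mathcal F(\alpha)\subset D$ be the family of sets whose lists are $\eps$-close to $\alpha$ in each coordinate. Then $|\mathcal F(\alpha)|\gtrsim m$.

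At most $n\lesssim m/d$ sets of size $r-1$ lie in members of $\mathcal F(\alpha)$. As long as one of them lies in a positive number of remaining members which is less than $\kappa d$, delete these members. For a small constant $\kappa>0$ some members survive. Induction on $r$ shows that at least $(\kappa d)^r/r!$ survive. Hence $m\asymp|\mathcal F(\alpha)|\asymp d^r$. In particular, $r$ does not depend on $\alpha$.

Since $t$ is asymptotically uniform on $[0,1]$, we can choose $\alpha$ in the support with $\sum\alpha_i=q_\infty$. We claim that $\alpha'_j\ge\alpha_j$ for every $\alpha'$ in the support and every $j$.

Suppose that $\alpha'_j<\alpha_j$, and take $\eps<(\alpha_j-\alpha_j')/r$. Let $X_1<\dots<X_r$ be the generators in a uniformly random member of $\mathcal F(\alpha)$. Put $Y=\sum X_i$ and $Y_i=Y-X_i$. The sum $Y$ determines the member, so
$$H(Y)=r\log d+O(1),\qquad H(Y_i)\ge(r-1)\log d-O(1).$$
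Let $W_1,\dots,W_j$ be independent of each other and of the $X_i$, and uniform on $\{g_k:a_k\le\alpha'_j+\eps\}$. Let $W$ be their sum. For $i\ge j$ we have $Y_i+W_1\in S\cap[0,c)$, so
$$H(Y_i+W_1)\le\log n\le(r-1)\log d+O(1).$$
By the inequality above, $H(Y_i+W)\le H(Y_i)+O(1)=(r-1)\log d+O(1)$.

Consider the event that $W_1,\dots,W_j$ are the $j$ smallest generators of a member of $\mathcal F(\alpha')$. There are $\gtrsim d^j$ such $j$-element sets, so the event has probability $\gtrsim1$. These sets lie in $D$ and therefore have distinct sums. Conditioned on the complement of the event, $Y_i+W$ has entropy at least $H(Y_i)$. By concavity of entropy, the bound on $H(Y_i+W)$ remains true after conditioning on the event. We impose this conditioning from now on, so that $H(W)=j\log d+O(1)$.

For $i\ge j$ we get
$$H(X_i\mid Y+W)\le H(X_i)+H(Y_i+W)-H(Y)=O(1).$$
Since $Y+W$ takes $O(m)$ values, it follows that $H(Y+W,X_j,\dots,X_r)\le r\log d+O(1)$. On the other hand, this entropy is at least
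$$H(X_j,\dots,X_r)+H(W)\ge(r-j+1)\log d+j\log d-O(1).$$
This contradiction proves the claim.

For every $\eps>0$ the claim gives
$$\E\sum_kx_k\omega_k\ge\sum_i\E\fl{\delta+\alpha_i-\eps}-o(1)=q-r\eps-o(1).$$
Now \eqref{nu} and $d\nu<q$ give $\sum\sigma_k=o(1)$, while $d\nu\ge1/3$.
\end{proof}

\subsection{An inequality for two generators}

Let $V$ be the space of functions on $[0,\infty)$ spanned by $\fl t$, $(t-1)_+$ and $\one_{t\ge1}$, and let $V_0=\{f\in V:0\le f\le\fl t\}$. Let $h$ be a finitely supported measure on $[0,\infty)$ of mass $P>0$. For $a\ge1$ and $X\ge0$ define
$$\tau_{a,X}(f)=\int\Big(f(t)-X\big(f(t+a)-f(t)\big)\Big)dh,\qquad\gamma(a)=\frac1{aP}\int\fl{\{t\}+a}\,dh.$$
Thus $\tau_{a,X}$ is the right hand side of \eqref{line} with $x_k$ replaced by a constant.

\begin{lemma}\label{pair}
Suppose that $\tau=\tau_{a,X}$ and $\tau'=\tau_{a',X'}$ are at least $-\eps$ on $V_0$. Put $\sigma=\tau(\fl t)$, $\sigma'=\tau'(\fl t)$, $A=aX-a'X'$ and $\Gamma=\gamma(a')-\gamma(a)$. Then
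$$PA\Gamma\le\sigma+\sigma'+O(\eps).$$
If $|\Gamma|\le\frac14$, then $PA\Gamma\le\frac12(\sigma+\sigma')+O(\eps)$. The implied constants are absolute.
\end{lemma}

\begin{proof}
We write the proof for $\eps=0$. The hypothesis is used a bounded number of times with bounded coefficients, so the general case is the same. By symmetry we may assume that $A,\Gamma>0$.

For $f\in V_0$ we have $\tau'(f)-\tau(f)\le\sigma'$. Put $u=1-\{t\}$. Taking $f=(t-1)_+$ and $f=\one_{t\ge1}$, we get
\begin{equation}\label{two}
PA-(X-X')\int_{t<1}u\,dh\le\sigma',\qquad(X-X')\int_{t<1}dh\le\sigma'.
\end{equation}
It follows that $PA\le2\sigma'$, and that $PA\le\sigma'$ if $X\le X'$. This proves the second statement, and the first one for $\Gamma\le\frac12$.

Put $\omega=\fl{\{t\}+a}$, $\omega'=\fl{\{t\}+a'}$ and $\Gamma(u)=\omega'/a'-\omega/a$, so that $\Gamma$ is the mean of $\Gamma(u)$. Since $\omega-1+u\le a<\omega+u$, we have $\frac1{1+u}<\frac\omega a\le\frac2{1+u}$, and similarly for $a'$. Thus $\Gamma(u)<\frac1{1+u}$. It remains to treat $X>X'$ and $\frac12<\Gamma<1$.

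Let $a\ge a'$. Then $A\ge a(X-X')$, and by \eqref{two} it suffices to check that $u\le a(1-\Gamma(u))$. For $a\ge1+u$ this follows from $\Gamma(u)<\frac1{1+u}$. For $a<1+u$ we have $\omega=\omega'=1$, so $a(1-\Gamma(u))\ge1$.

Let $a<a'$, and write $a'-a=j+g$ with $j\in\mathbb Z$ and $0\le g<1$. Then $\omega'-\omega=j+\one_I$ for an arc $I$ of length $g$. Let $pP$ be the $h$-measure of the set $\{t\}\in I$, and let $\mu=\max\Gamma(u)>\frac12$.

If $\omega\ge2$ then $\Gamma(u)\le\frac1{2+u}$. If $\omega'\ge4$ then $\Gamma(u)\le\frac4{3+u}-\frac1{1+u}\le\frac12$. So $\mu$ is attained with $\omega=1$ and $\omega'\in\{2,3\}$, and $a<2$. There are two possibilities.
\begin{enumerate}
\item $\mu=\frac2{a'}-\frac1a$. Then $a'<\frac{4a}{2+a}<2$, so $j=0$ and $\mu=\frac{a-g}{a(a+g)}\le\frac1{1+2g}$.
\item $\mu=\frac3{a'}-\frac1a$. Then $a+1<a'<\frac{6a}{2+a}<3$, so $j=1$, $g<0.08$ and $\mu<\frac3{a+1}-\frac1a<0.54$.
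\end{enumerate}
In both cases $\Gamma(u)=\mu$ on $I$ and $\Gamma(u)\le j/6$ outside $I$. Hence
$$\tfrac12<\Gamma\le\mu p+\tfrac j6(1-p).$$
This gives $p\ge(1+2g)\Gamma$ in the first case and $p>0.89$ in the second. So $p-g\ge\Gamma$ in both.

Suppose that $A\le X'$. The function $f=\{t\}\one_{t\ge1}$ lies in $V_0$, and $X>X'$ gives
$$\sigma'\ge\tau'(f)-\frac{1+X'}{1+X}\,\tau(f)\ge X'\int\big(\{t+a\}-\{t+a'\}\big)dh=X'P(p-g)\ge PA\Gamma.$$

Suppose that $A>X'$. Then $X-X'\le(1+j+g)A$. Add the inequalities \eqref{two} with weights $\mu$ and $1-\mu$. The function $1-\mu-\mu u$ is nonnegative on $I$ and at least $1-2\mu$ elsewhere, so
$$\sigma'\ge PA\big(\mu-(1+j+g)(2\mu-1)(1-p)\big).$$
In both cases $(1+j+g)(2\mu-1)\le\mu-j/6$. Therefore $\sigma'\ge PA\Gamma$.
\end{proof}

\subsection{The case $q\to\infty$}

To finish the proof of Theorem \ref{defect}, suppose that $q\to\infty$ and $\bs\ge\kappa\nu$ for a constant $\kappa>0$. Then $\nu$ is bounded by \eqref{sum}, and $1/d=o(\nu)$. Put
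$$Q_{kl}=\sigma_k+\sigma_l-\E[(a_kx_k-a_lx_l)(\gamma_l-\gamma_k)]=2\nu-\E[a_kx_k\gamma_l]-\E[a_lx_l\gamma_k].$$
Note that $Q_{kl}=O(\nu)$. Inequality \eqref{T} with $\psi=\frac1d\sum\gamma_l$ gives
\begin{equation}\label{Q}
\frac1{d^2}\sum_{k,l}Q_{kl}\le\frac{2\nu}d.
\end{equation}
We will show that the left hand side is $\gtrsim\nu$.

Assume that the distribution of $a_k$ converges on $[1,\infty]$. Choose $R\to\infty$ so that the proportion of indices with $a_k\ge R$ tends to the mass at $\infty$, and call these indices \emph{heavy}. Fix $\eps>0$, and fix $M$ so that eventually at most $\eps d$ indices have $M<a_k<R$.

Cut $[1,M]$ into intervals of length at most $\eps$, and group the indices with $a_k\le M$ into bins $B$ accordingly. Assume that each $\rho_B=|B|/d$ converges, and discard the bins with limit zero. Call the indices in the remaining bins \emph{light}. The indices that are neither light nor heavy contribute $O(\eps\nu)$ to \eqref{Q} and to $\bs$.

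\smallskip
\emph{Two heavy indices.} Here $\gamma_l-\gamma_k=o(1)$, so $Q_{kl}=\sigma_k+\sigma_l+o(\nu)$.

\smallskip
\emph{A light index $k$ and a heavy index $l$.} We have $a_k\gamma_l\le(2+o(1))\omega_k$ and $a_l\gamma_k\le(2+o(1))\omega_l$. Thus
$$Q_{kl}\ge2\sigma_l-2\E[x_k\omega_k]-o(\nu).$$
Apply \eqref{line} to $G=\min(\fl t,\sqrt R)$. Since $x^{(l)}=x$ for $t<R$, we get
$$\E[x_k\omega_k;\,t\le\sqrt R-M]\le\E G\le\sigma_l+o(\nu).$$
Also $\sum_k\E[x_k\omega_k;\,t>\sqrt R-M]\le4q\,\PP(t>\sqrt R-M)=o(d\nu)$. So these pairs contribute at least $-o(\nu)$ to \eqref{Q}.

\smallskip
\emph{Two light indices.} Choose one value $a_B$ of $a_k$ in each bin, and put $X_B(x)=|B|^{-1}\sum_{k\in B}x_k$. We have $\sum\rho_BX_B\le6\nu$, so the vector $(X_B/\nu)_B$ lies in a fixed cube. Fix a finite Lipschitz partition of unity on this cube with supports of diameter at most $\eps/M$.

Let $\beta_j(x)$ be the corresponding nonzero functions on $D$, and let $X_{B,j}$ be the values of $X_B$ at a point of the support of $\beta_j$. Define measures $h_j$ by $\int f\,dh_j=\E[\beta_jf(t)]$, and put $\nu_j=\int\fl t\,dh_j$.

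Subtracting $\ee_k$ from $x$ changes $\beta_j$ by $O(1/(d\nu))$. Hence for $f\in V_0$ identity \eqref{line} gives
\begin{equation}\label{cell}
0\le\frac1{|B|}\sum_{k\in B}\E\big[(\beta_jf(t))(x^{(k)})\big]=\int f\,dh_j-\frac1{|B|}\sum_{k\in B}\E\big[\beta_jx_k\big(f(t+a_k)-f(t)\big)\big]+o(\nu).
\end{equation}
Denote this quantity for $f=\fl t$ by $\sigma_{B,j}$. Then $\sum_j\sigma_{B,j}$ is the mean of $\sigma_k$ over $B$. By \eqref{cell}, both $\sigma_{B,j}$ and $\E[\beta_jX_B]$ are at most $\nu_j+o(\nu)$.

Let $Z_B$ be the arc, of length at most $\eps$, on which the functions $\omega_k$ with $k\in B$ do not all agree. For each $j$, the bins with $X_{B,j}>\nu/\sqrt\eps$ have $\sum\rho_B=O(\sqrt\eps)$. For them we use the bound on $\E[\beta_jX_B]$, and for the other bins we use the length of $Z_B$. This gives
$$\sum_B\rho_B\E[X_B;\,\delta\in Z_B]=O(\sqrt\eps\,\nu).$$
Also $\sum_{B,B'}\rho_B\rho_{B'}\E[a_BX_B;\,\delta\in Z_{B'}]=O(\eps\nu)$, since $\sum a_kx_k\le2q$.

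Consequently we may replace $a_k$ by $a_B$, and then $X_B$ by $X_{B,j}$, both in \eqref{cell} and in the expectations $\E[\beta_j(a_kx_k-a_lx_l)(\gamma_l-\gamma_k)]$. The errors, summed over $j$ and averaged over the indices, are $O(\sqrt\eps\,\nu)$. After these replacements Lemma \ref{pair} applies to $h_j$ and any two bins.

For each $j$, sort the bins into six classes on which $\gamma(a_B)\in[\frac12,2]$ varies by at most $\frac14$. By Lemma \ref{pair}, pairs of light indices contribute to \eqref{Q} at least
$$\sum_j\sum_B\rho_B\sigma_{B,j}\sum_{B'\text{ in the class of }B}\rho_{B'}-O(\sqrt\eps\,\nu).$$
Put $\theta=\kappa/14$. Drop the classes with fewer than $\theta d$ indices, treating the heavy indices as a seventh class. We find that the left hand side of \eqref{Q} is at least
$$\theta(\bs-7\theta\nu)-O(\sqrt\eps\,\nu)\ge\big(\kappa^2/28-O(\sqrt\eps)\big)\nu,$$
with implied constants independent of $\eps$. For small $\eps$ this contradicts \eqref{Q}. Theorem \ref{defect} is proved.

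\section{Semigroups with small defect}\label{sec:small}

\subsection{The size of the generators}

\begin{lemma}\label{large}
For every constant $A\ge1$, almost all $k$ satisfy $a_k>A\nu$.
\end{lemma}

\begin{proof}
Suppose that $\gtrsim d$ indices have $a_k\le A\nu$. Then $\nu\ge1/A$. For a constant $L\ge2A$ apply \eqref{line} to $G=(t-L\nu)_+\le\fl t$, and average over these indices. By Theorem \ref{defect},
$$\E(t-L\nu)_+\le o(\nu)+O(q/d)\,\PP\big(t>(L-A)\nu\big)=\big(o(1)+O(1/L)\big)\nu,$$
where the constant in $O(1/L)$ does not depend on $L$. Reversing each line parallel to $\ee_k$, we see that $\E(a_kx_k-L\nu)_+\le\E(t-L\nu)_+$ for every $k$.

If $a_k\ge2L\nu$, then $a_kx_k\le2(a_kx_k-L\nu)_+$, so \eqref{nu} gives $\sigma_k\ge\nu/2$ for large $L$. Therefore, after enlarging $A$ to a suitable integer, there is a set $K$ of almost all indices on which $a_k\le A\nu$ and $\sigma_k=o(\nu)$.

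For $k\in K$ put $l_k=\lceil\nu/(4a_k)\rceil$ and $v_k=l_k\ee_k$. Then $\nu/4\le l_ka_k\le2A\nu$. Let $f(x)$ be the proportion of $k\in K$ with $x_k\ge l_k$. The probability $\PP(x_k=j)$ does not increase with $j$, and $\PP(x_k<16l_k)\ge\frac12$ by \eqref{nu}. Hence $\E f\le31/32$.

On the other hand, $\sum a_kx_k>d\nu-t$ implies
$$\frac34\nu\le L\nu f(x)+\frac1d\Big(t+\sum_k(a_kx_k-L\nu)_++\sum_{k\notin K}a_kx_k\Big).$$
So we can fix an integer $L$ with $\PP(f\ge\frac1{2L})\ge0.995$.

Fix a large $r$. Choose a random $r$-element set $R\subset K$ and an independent random congruence class. For distinct $i,j\in R$ let $y^{ij}$ be the unique vector of this class with $y^{ij}-v_i-v_j\in D$. Define the \emph{block} of $y=y^{ij}$ to be $\{k\in R:y_k\ge l_k\}$. It contains $i$ and $j$. Denote its size by $b(y)r$.

We claim that with probability $1-o(1)$ the blocks of distinct vectors share fewer than $20A+4$ elements. Suppose that the blocks of $y=y^{ij}$ and $y'=y^{i'j'}$ share that many. Let $v$ be the sum of $v_k$ over $20A$ common elements other than $i,j,i',j'$. The point $y-v-v_i-v_j$ lies in $D$ and has $t\ge5A\nu$. Add $v_i$ to it, and then $v_j$.

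If the step in direction $k$ leaves $D$, then its starting point $x$ has $t(x^{(k)})\ge A\nu$. For a given choice of indices the class of $x$ is uniformly distributed, so this has probability at most $\sigma_k/\fl{A\nu}=o(1)$. There are boundedly many choices of indices in $R$. Hence, outside an event of probability $o(1)$, both $y-v$ and $y'-v$ lie in $D$. They are congruent, so $y=y'$. This proves the claim.

Call $y$ \emph{big} if $b(y)\ge\frac1{4L}$. The point $x=y^{ij}-v_i-v_j$ is uniform on $D$ and independent of $R$, so the mean of $|b(y^{ij})-f(x)|$ is $O(r^{-1/2})$. Thus for large $r$ the vector $y^{ij}$ is big with probability at least $0.99$, and the mean of $b(y^{ij})$ is at most $0.97$.

By the claim, any $N$ blocks of distinct vectors have total size at most $r+N^2(20A+4)$. For large $r$ it follows that there are fewer than $8L$ big vectors, and that $\sum_{\rm big}b(y)\le1+O(1/r)$. The proportion $p(y)$ of pairs $(i,j)$ with $y^{ij}=y$ is at most $b(y)^2$. By the Cauchy--Schwarz inequality,
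$$\sum_yp(y)b(y)\ge\frac{\big(\sum_{\rm big}p(y)\big)^2}{1+O(1/r)}.$$
Taking means, we get $0.97\ge0.99^2-O(1/r)-o(1)$. This is false for large $r$.
\end{proof}

\subsection{Concentration of the generators}

Let $a_0$ be a median of the list $a_1,\dots,a_d$, chosen among its members. Put
$$\omega_0=\fl{\delta+a_0},\qquad\gamma_0=\omega_0/a_0,\qquad s=q/a_0,\qquad\lambda=s/d.$$
Then $\nu<a_0\lambda\le3\nu$, and $\lambda\to0$ by Lemma \ref{large}. The same lemma shows that $\E x_k=o(1)$ for almost all $k$. By \eqref{z}, \eqref{sum} and \eqref{pi} we get $\bs\to0$ and $\pi\to0$.

\begin{definition}
A pair $(y,k)$ with $y\in D$ is \emph{admissible} if $y_k=0$, $y+\ee_k\in D$ and $t(y+\ee_k)<1$.
\end{definition}

\begin{lemma}\label{adm}
The following statements hold.
\begin{enumerate}
\item The set $K_0=\{k:|a_k-a_0|<1\}$ contains almost all $k$, and $\E[\fl t;\,|t-a_0|>2]=o(\nu)$.
\item There are $o(sm)$ non-admissible pairs $(y,k)$ with $t(y)\ge\max(1,a_0-1)$.
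\item $\pi\lesssim\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{defect}, $\sum_k\E[x_k\omega_k]=(1-o(1))d\nu$. The terms with $t(x)\ge1$ contribute at most $4q\pi$. The terms with $x_k\ge2$ contribute at most $8q\pi$, as one sees by passing to $y=x-\ee_k$. The other nonzero terms correspond to admissible pairs $(y,k)$ and equal $\fl{t(y)}$. Hence
$$\sum_k\E\big[\fl{t(y)};\ (y,k)\text{ is not admissible}\big]=o(d\nu).$$
This gives (2). It also shows that $\E[\fl t;\,t\notin[a_k,a_k+1)]=o(\nu)$ for almost all $k$. Any two such intervals meet, and (1) follows.

Finally, $\E x_k\lesssim\lambda$ on $K_0$. So \eqref{z} and \eqref{sum} give $\bs\le O(\lambda)+o(\pi)$, while \eqref{pi} gives $\pi\lesssim\lambda+\bs$.
\end{proof}

\begin{theorem}\label{narrow}
One has $s\to\infty$, and $a_k=a_0+o(1)$ for almost all $k$.
\end{theorem}

\begin{proof}
Assume that the distribution of $a_k-a_0$ converges to a measure $\rho$ on $[-1,1]$. For fixed $j$ consider the tuples $(z,k_1,\dots,k_j)$ with the following properties: $z\in D$, the $k_i\in K_0$ are distinct, $z_{k_i}=0$, and $x=z+\sum\ee_{k_i}$ is a point of $D$ with $t(x)<1$.

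Suppose that there are $\gtrsim s^jm$ such tuples, and choose one uniformly. Given its other entries, $k_j$ is uniform among the $k\in K_0$ for which $(x-\ee_{k_j},k)$ is admissible. Every point of $D$ has $O(s)$ nonzero coordinates in $K_0$. By Lemma \ref{adm}(2), replacing $k_j$ by an independent uniform element of $K_0$ changes the distribution of the tuple by $o(1)$ in total variation. By symmetry we can do this for each $k_i$ in turn. Thus, up to $o(1)$, the variables $z,k_1,\dots,k_j$ are independent and the $k_i$ are uniform.

Suppose that $s$ is bounded. Since $\PP(x_k\ge1)\le\pi\lesssim s/d$, almost all $x$ are supported in $K_0$. By Lemma \ref{adm}(2), almost all $x$ are sets with $t(x)<1$. Along a subsequence almost all of them have the same size $r\ge1$. For bounded $q$ this is Lemma \ref{bounded}. For $q\to\infty$ we have $a_0\to\infty$, and the size is $s+o(1)$.

If $r=1$ then $m=(1+o(1))d$, and the conjecture holds by \cite{sam}. If $r\ge2$, take $j=r$. Almost all tuples have $z=0$, and $t(x)$ is asymptotically uniform on $[0,1]$. So the convolution power $\rho^{*r}$ is uniform on an interval. This is impossible, because the Fourier transform of $\rho$ is entire, while that of a uniform distribution has simple zeros.

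Hence $s\to\infty$. There are $\gtrsim sm$ admissible pairs with $k\in K_0$, so there are $\gtrsim s^jm$ tuples for every fixed $j$. Therefore each $\rho^{*j}$ is supported in an interval of length $1$, and $\rho$ is a point mass. It sits at $0$ because $a_0$ is a median.
\end{proof}

\begin{lemma}\label{flat}
Uniformly over intervals $J\subset[1,\infty)$, one has $\PP(t\in J)=\lambda\,|J\cap[a_0,a_0+1]|+o(\lambda)$.
\end{lemma}

\begin{proof}
Let $K$ be a set of almost all indices on which $a_k=a_0+o(1)$, and let $N=\sum_{k\in K}x_k$. Then $N\lesssim s$. The means of $t$ and of $\sum_{k\notin K}a_kx_k$ are $o(q)$, so $\E|N-s|=o(s)$.

Outside an arc of length $o(1)$ we have $\omega_k=\omega_0$ for all $k\in K$. By \eqref{z},
$$\sum_{k\in K}(z_k+\sigma_k)=s\,\E[a_0-\omega_0]+o(s)=o(s).$$
The other indices contribute at most $o(d)\pi=o(s)$. So $\bs=o(\lambda)$ by \eqref{sum}.

Now apply \eqref{line} to $G=\one_J(t)$ and average over $k\in K$. The left hand side is $o(\lambda)$. In the last term, the points with $t\ge1$ contribute $O(\lambda\pi)$. The other points contribute $\lambda\PP(\delta+a_0\in J)+o(\lambda)$.
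\end{proof}

\subsection{Generators far from the median}

For $0<\eps\le\frac12$ put
$$K=\{k:|a_k-a_0|\le\eps\},\qquad\psi=\sum_{l\in K}\omega_l\Big/\sum_{l\in K}a_l,$$
and define $T_k$ as in Lemma \ref{counter}. We regard $\psi$ as a function of $\delta\in[0,1)$. Note that $|\psi-1|\lesssim1/a_0$.

\begin{lemma}\label{far}
Uniformly in $k$ and in $\eps$ such that $|K|\ge d/2$, one has
$$T_k\le-\lambda\min\big((a_k-a_0)^2,1\big)+o(\lambda).$$
\end{lemma}

\begin{proof}
By Lemmas \ref{adm}(1) and \ref{flat}, a subset $U\subset\{t\ge1\}$ of probability $o(\lambda)$ has $\E[t;U]=o(\nu)$. One such subset consists of the points with $t\ge1$ and $t\notin[a_0,a_0+1]$. Another is
$$U_k=\{y\in D:y+\ee_k\in D,\ t(y+\ee_k)\ge1\},$$
because $t(y)$ and $t(y+\ee_k)$ cannot both lie in $[a_0,a_0+1]$.

Write
$$T_k=\E[\delta(y)-t(y^{(k)})]+\E[a_kx_k(\psi-1)],$$
and distribute the last term among the $x_k$ points $y$ preceding $x$ on its line. A point with $y^{(k)}=y$ contributes $-\fl t$. A point of $U_k$ contributes at most $O(1+t/a_0)$. Any other point has $t-a_k\in[0,1)$, and it contributes $a_k\psi(t-a_k)-\fl t=O(1+t/a_0)$. So the two subsets above contribute at most $o(\lambda)$.

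Put $R=a_k-a_0$. Split $[a_0,a_0+1]$ into the interval $J$ where $t-a_k\in[0,1)$ and its complement $J'$. By Lemma \ref{flat},
$$T_k/\lambda\le\Phi-\int_{J'}\min(\fl t,5)\,dt+o(1),\qquad\Phi=\int_J\big(a_k\gamma_0(t-a_k)-\fl t\big)dt.$$
Here we replaced $\psi$ by $\gamma_0$. This costs a constant times the mean of $|a_l-a_0|$ over $K$, which is $o(1)$ uniformly in $\eps$ by Theorem \ref{narrow}.

For $|R|\ge1$ we have $\Phi=0$, and the lemma follows. Let $|R|<1$. The integrand of $\Phi$ equals $\fl{t-R}-\fl t+R\gamma_0$, so $\Phi\le3|R|$. Since $|J'|=|R|$, this settles the case $a_0>4$.

For $a_0\le4$ the right hand side is $a_k\int_J\gamma_0(t-a_k)\,dt-a_0+o(1)$. The function $\gamma_0$ is nondecreasing on $[0,1)$ and has integral $1$. So, up to $o(1)$, this expression is at most $R$ for $R<0$, and at most $(a_0+R)(1-R)-a_0\le-R^2$ for $R\ge0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:end}

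Let $\eps\to0$ so slowly that $K$ contains almost all indices and $T_k\le0$ for $k\notin K$. Split the complement of $K$ into
$$B_0=\{k:\eps<|a_k-a_0|\le\tfrac12\},\qquad F=\{k:|a_k-a_0|>\tfrac12\}.$$
By \eqref{T} and Lemma \ref{far},
\begin{equation}\label{goal}
\sum_{k\in K}T_k\ge\frac14+\frac{\lambda|F|}5-o(1).
\end{equation}
We will contradict this inequality. Put
$$\Sigma=\sum_{k\in K}\sigma_k,\qquad\eta=\frac1s+\frac1{|K|}\sum_{k\in K}|a_k-a_0|.$$
Note that $\eta s\ge1$ and $1/m\le\lambda/s=o(\eta)$. By \eqref{nu},
\begin{equation}\label{loss}
\sum_{k\in K}T_k+\Sigma=\E\sum_{k\in K}x_k\theta_k,\qquad\theta_k=a_k\psi-\omega_k=\frac1{|K|}\sum_{l\in K}\big(\omega_l-\omega_k-(a_l-a_k)\psi\big).
\end{equation}

\subsection{Bins}

Choose $R\to\infty$ with $R\eps\to0$ and $R=o(s)$. Cut $K$ into bins of consecutive indices as follows. The first and the last bins have $\lceil R/\lambda\rceil$ elements. The size of any other bin is comparable to $R^{-1/3}$ times the number of elements of $K$ on its smaller side.

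For a bin $B$ let $\rho_B=|B|/|K|$ and $s_B=\lambda|B|$. Let $a_B$ be one of the numbers $a_k$ with $k\in B$, and let $w_B$ be the diameter of the set of these numbers. Then
\begin{equation}\label{bins}
\max\rho_B=o(1),\qquad\sum_B\frac1{s_B}=o(1),\qquad\sum_Bs_Bw_B=o(\eta s).
\end{equation}
Indeed, the first sum is bounded by two geometric series with sum $O(R^{-1/3})$. In the second sum, the outer bins give $O(R\eps)$ and the others give $O(R^{-1/3}\eta s)$.

Put $N_B(x)=\sum_{k\in B}x_k$. In the next two lemmas we also count $B_0$ as a bin, with $s_{B_0}=\lambda|B_0|+\sqrt s=o(s)$.

\begin{lemma}\label{cap}
There is a constant $C$ such that for every large fixed $M$
$$\sum_B\E[N_B;\,N_B\ge2Ms_B]\le C\Sigma/M+o(1).$$
\end{lemma}

\begin{proof}
The implied constants in this proof do not depend on $M$. Put
$$\chi_B=\min\Big(1,\Big(\frac{N_B}{Ms_B}-1\Big)_+^2\Big),\qquad\overline\chi=\frac1{\lambda|K|}\sum_Bs_B\chi_B.$$
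Since $\sum N_B\lesssim s$, we have $\overline\chi\lesssim1/M$. For $k\in B$ apply \eqref{line} to $G_k=\fl t\,(2\overline\chi\one_{k\in K}-\chi_B)$, and sum over $k\in K\cup B_0$. The left hand side is at most $O(\Sigma/M)$.

On the right hand side, $\sum_kG_k\ge\fl t\lambda^{-1}\sum s_B\chi_B$. Subtracting $\ee_k$ from $x$ increases $\fl t$ by $\omega_k\asymp a_0$ and does not increase $\overline\chi$. It decreases $\chi_B$ by $O(\sqrt{\chi_B}/N_B)$. So for some constant $\kappa>0$ the right hand side is at least the mean of
$$\sum_B\Big(\fl t\lambda^{-1}s_B\chi_B+\kappa a_0N_B\chi_B-O(a_0s_B\chi_B)-O\big((\fl t+a_0)\sqrt{\chi_B}\big)\Big).$$
Now use $\sqrt{\chi_B}\le s_B\chi_B+1/s_B$, $\lambda\to0$ and $N_B\chi_B\ge Ms_B\chi_B$. For large $M$ the mean is at least
$$\frac{\kappa a_0}2\sum_B\E[N_B\chi_B]-O(\nu+a_0)\sum_B\frac1{s_B}.$$
It remains to divide by $a_0\ge\max(1,\nu)$.
\end{proof}

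\begin{lemma}\label{avg}
One has $\Sigma\lesssim\eta s$. Let $f_B$ be uniformly bounded nonnegative functions on $D$. If $\sum_Bs_B\E f_B$ is $O(\eta s)$, respectively $o(\eta s)$, then so is $\sum_B\E[N_Bf_B]$.
\end{lemma}

\begin{proof}
By Lemma \ref{cap},
\begin{equation}\label{capped}
\sum_B\E[N_Bf_B]\le2M\sum_Bs_B\E f_B+O(\Sigma/M)+o(1).
\end{equation}
Take $f_B=\max_{k\in B}|\theta_k|$ for $B\subset K$, and $f_{B_0}=0$. Then $f_B\le2$ and $\E f_B\lesssim|a_B-a_0|+w_B+\eta$. By \eqref{goal} and \eqref{loss}, we get $\Sigma\le O(M\eta s)+O(\Sigma/M)$. A large fixed $M$ gives $\Sigma\lesssim\eta s$. The other statements now follow from \eqref{capped}, since $M$ is arbitrary.
\end{proof}

From now on, sums over bins do not include $B_0$.

\begin{lemma}\label{rep}
For every arc $J$ one has $\PP(t\ge1,\ \delta\in J)\lesssim\lambda(|J|+\eta)$. Let each $f_B(\delta)$ be a nonnegative combination of indicators of arcs with uniformly bounded sum of coefficients, and suppose that $\sum s_B\int f_B=O(\eta s)$. Then
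$$\sum_B\sum_{k\in B}\E[(x_k-1)_+f_B]=o(\eta s).$$
\end{lemma}

\begin{proof}
At least $|K|/2$ indices $k\in K$ have $|a_k-a_0|\le2\eta$. Count the pairs $(y,k)$ with such $k$, $t(y)\ge1$ and $\delta(y)\in J$. At most $m\Sigma\lesssim m\eta s$ of them have $y+\ee_k\notin D$. For the others, $\delta(y+\ee_k)$ lies in a fixed arc of length $|J|+4\eta$, and each point $y+\ee_k$ occurs $O(s)$ times. This proves the first statement.

Passing to $y=x-\ee_k$, we get
$$\sum_{k\in B}\E[(x_k-1)_+;\,\delta\in J]\le\E[N_B;\,t\ge1,\ \delta\in J']$$
for an arc $J'$ of length at most $|J|+w_B$. Since $\lambda\to0$, the second statement follows from the first one and Lemma \ref{avg}.
\end{proof}

\subsection{Comparison of two bins}

For bins $B<B'$ we use the following notation. Let $g=a_{B'}-a_B>0$, and let $I$ be the arc of length $g$ with $\fl{\delta+a_{B'}}-\fl{\delta+a_B}=\one_I$. Let $X(x)$ and $X'(x)$ be the proportions of indices $k$ with $x_k\ge1$ in $B$ and in $B'$. Put $W=\lambda+X+X'$. For a quantity $U$ depending on $x,B,B'$ write
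$$\langle U\rangle=|K|\sum_{B<B'}\rho_B\rho_{B'}\E U.$$

In \eqref{loss} we can replace $x_k$ by $\min(x_k,1)$, by Lemma \ref{rep}. Keeping $\psi$ unchanged, we can then replace each $a_k$ by the number $a_B$ of its bin, by \eqref{bins} and Lemma \ref{avg}. We obtain
\begin{equation}\label{loss2}
\sum_{k\in K}T_k+\Sigma=\big\langle(X-X')(\one_I-g\psi)\big\rangle+o(\eta s).
\end{equation}

Fix a large constant $L$ and put $\beta=L^{-2}$. For $B<B'$ define
$$\zeta=\frac{X-X'}{\beta W},\qquad\chi=\max\big(-1,\min(1,\zeta^3)\big),\qquad\phi(t)=2\beta\min\Big(L,\Big(L-\frac{t-a_B}g\Big)_+\Big).$$
Thus $\chi$ detects an imbalance between the two bins, while $\phi$ detects the points where $t$ is too small to add a generator from $B'$. Put $\phi_1=\phi(t+a_B)$ and $\phi_2=\phi(t+a_{B'})$. Inequality \eqref{capped} with a fixed $M$ gives
\begin{equation}\label{err}
\big\langle2W\big(\one_I+g+L^{-1}\one_{t\le Lg}\big)\big\rangle\le C_1\eta s,
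\end{equation}
where $C_1$ does not depend on $L$.

We have $\phi_2\le\phi_1\le2\beta L\one_{t\le Lg}$, and $\phi_1-\phi_2=2\beta$ for $t\le(L-1)g$. Hence for $|\zeta|<1$
\begin{equation}\label{edge}
X\phi_1-X'\phi_2\ge\beta(X+X')\one_{t\le(L-1)g}-2\beta L^{-1}W\one_{t\le Lg}.
\end{equation}

\begin{lemma}\label{gain}
One has $\Sigma\ge\big\langle(X-X')\chi+(1-|\chi|)(X\phi_1-X'\phi_2)\big\rangle-o(\eta s)$.
\end{lemma}

\begin{proof}
For $B<B'$ put $G_{BB'}=\chi+(1-|\chi|)\phi(t)$ and $G_{B'B}=-G_{BB'}$, and put $G_{BB}=0$. For $k\in B'$ let $G_k=\sum_B\rho_BG_{BB'}$. Then $|G_k|\le1$ and $\sum_{k\in K}G_k=0$. Therefore
$$\Sigma\ge\sum_{k\in K}\E[G_k(y);\,t(y)\ge1,\ y+\ee_k\notin D]=-\sum_{k\in K}\E[G_k(x-\ee_k);\,x_k\ge1].$$
The right hand side turns into the required expression after two replacements.

First, we replace $\phi(t+a_k)$ by its value at the representative of the bin of $k$. The function $\phi$ is monotone and bounded by $1$, and both values vanish for $t\ge1$. So for a bin $B$ the change is bounded by a function with mean $O(w_B+1/m)$. The total error is $o(\eta s)$ by Lemma \ref{avg}.

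Second, we replace $\chi(x-\ee_k)$ by $\chi(x)$. For $k\in B$ this changes $\zeta$ by $O(1/(|B|W))$, which is $O(1/s_B)$. So the change of $\chi$, multiplied by $X$, is
$$O\Big(\frac\lambda{s_B}\big(|\chi|^{2/3}+s_B^{-2}\big)\Big).$$
Note that $(X-X')\chi\ge\beta\lambda|\chi|^{4/3}$. Hence for every fixed $\kappa>0$ this error is at most $\kappa(X-X')\chi+O(\lambda/s_B^2)$. The same holds for $B'$. By \eqref{bins}, the total error is at most $2\kappa\langle(X-X')\chi\rangle+o(1)$.

With $\kappa=\frac14$, inequalities \eqref{err}, \eqref{edge} and $\Sigma\lesssim\eta s$ show that $\langle(X-X')\chi\rangle\lesssim\eta s$. Since $\kappa$ is arbitrary, the second error is also $o(\eta s)$.
\end{proof}

\begin{lemma}\label{strip}
One has $\big\langle(X+X')\one_{t\le(L-1)g}\big\rangle\ge\frac{L-1}{12}(\eta s-1)-\lambda|F|-o(\eta s)$.
\end{lemma}

\begin{proof}
For $\delta>0$ let $f(\delta)$ be the sum of $\rho_B$ over the bins with $|a_B-a_0|\ge2\delta/(L-1)$, and let $f(0)=0$. By \eqref{bins},
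$$\int_0^1f=\frac{L-1}2\Big(\eta-\frac1s\Big)+o(\eta).$$

For every bin $B$, the bins $B'$ with $|a_{B'}-a_B|\ge\delta/(L-1)$ have total weight at least $f(\delta)/3$. Indeed, if $|a_B-a_0|\le\delta/(L-1)$, they include all bins counted by $f$. Otherwise they include all bins on the other side of the median. So the left hand side of the lemma is at least $\frac13\E[N'f;\,t<1]$, where $N'=\sum_{k\in K}\min(x_k,1)$.

For $t<1$ we have $\sum a_kx_k\ge q$, and hence
$$N'\ge\frac s2-\sum_{k\in K}(x_k-1)_+-N_{B_0}-\frac1{a_0}\sum_{k\in F}a_kx_k.$$
Multiply by $f\one_{t<1}$ and average. By Lemma \ref{rep}, the first term gives $\frac s2\int f-o(\eta s)$ and the second gives $o(\eta s)$. The third gives $o(\eta s)$ by Lemma \ref{avg}, since $s_{B_0}=o(s)$. The last gives at most $2\lambda|F|$ by \eqref{nu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{loss2} and Lemma \ref{gain}, $\sum_{k\in K}T_k\le-\langle\Xi\rangle+o(\eta s)$, where
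$$\Xi=(X-X')\chi+(1-|\chi|)(X\phi_1-X'\phi_2)-(X-X')(\one_I-g\psi).$$
We claim that at every point
$$\Xi\ge\frac\beta2(X+X')\one_{t\le(L-1)g}-2\beta W\big(\one_I+g+L^{-1}\one_{t\le Lg}\big).$$

If $|\zeta|\ge1$, then $\Xi\ge|X-X'|(1-|\one_I-g\psi|)$. Since $g=o(1)$, this is nonnegative, and outside $I$ it is at least $\beta W/2$. If $|\zeta|<1$, then $|X-X'|\le\beta W$ and $(X-X')\chi=\beta W|\chi|^{4/3}$. In this case the claim follows from \eqref{edge} and $|\chi|^{4/3}+1-|\chi|\ge\frac12$.

Take $L=24(C_1+1)+1$. The claim, \eqref{err} and Lemma \ref{strip} give
$$\sum_{k\in K}T_k\le-\beta(C_1+1)(\eta s-1)+\beta C_1\eta s+\frac\beta2\lambda|F|+o(\eta s).$$
Far enough along the sequence, the right hand side is at most
$$\beta(C_1+1)+\frac\beta2\lambda|F|\le\frac1{24}+\frac{\lambda|F|}5.$$
This contradicts \eqref{goal}. Hence there is no infinite sequence of counterexamples.
\end{proof}

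\begin{thebibliography}{99}

\bibitem{BGOW} W. Bruns, P. Garc\'ia-S\'anchez, C. O'Neill, D. Wilburne. Wilf's conjecture in fixed multiplicity. Internat. J. Algebra Comput. {\bf 30} (2020), 861--882.

\bibitem{del} M. Delgado. Conjecture of Wilf: a survey. In: Numerical Semigroups, Springer INdAM Ser. {\bf 40} (2020), 39--62.

\bibitem{DEF} M. Delgado, S. Eliahou, J. Fromentin. A verification of Wilf's conjecture up to genus 100. J. Algebra {\bf 664} (2025).

\bibitem{E1} S. Eliahou. Wilf's conjecture and Macaulay's theorem. J. Eur. Math. Soc. {\bf 20} (2018), 2105--2129.

\bibitem{E2} S. Eliahou. A graph-theoretic approach to Wilf's conjecture. Electron. J. Combin. {\bf 27} (2020), no. 2, Paper 2.15.

\bibitem{FGH} R. Fr\"oberg, C. Gottlieb, R. H\"aggkvist. On numerical semigroups. Semigroup Forum {\bf 35} (1987), 63--83.

\bibitem{KV} V. Kaimanovich, A. Vershik. Random walks on discrete groups: boundary and entropy. Ann. Probab. {\bf 11} (1983), 457--490.

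\bibitem{MS} A. Moscariello, A. Sammartano. On a conjecture by Wilf about the Frobenius number. Math. Z. {\bf 280} (2015), 47--53.

\bibitem{sam} A. Sammartano. Numerical semigroups with large embedding dimension satisfy Wilf's conjecture. Semigroup Forum {\bf 85} (2012), 439--447.

\bibitem{tao} T. Tao. Sumset and inverse sumset theory for Shannon entropy. Combin. Probab. Comput. {\bf 19} (2010), 603--639.

\bibitem{wilf} H. Wilf. A circle-of-lights algorithm for the ``money-changing problem''. Amer. Math. Monthly {\bf 85} (1978), 562--565.

\bibitem{zhai} A. Zhai. An asymptotic result concerning a question of Wilf. arXiv:1111.2779.

\end{thebibliography}
\end{document}
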